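\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Lip}{Lip}

\title{Periodic Optimization of Typical Smooth Observables\\ over Axiom A Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the invariant measures that maximize the average of a $C^r$ observable, $2\le r\le\infty$, over an Axiom A diffeomorphism $T$. No conformality or bunching is assumed. We show that an open, dense and prevalent set of observables has a unique maximizing measure, carried by a periodic orbit, in two cases: for every $T$ in dimension three, and for a generic $T$ without cycles in any dimension. The first case proves the smooth Yuan--Hunt conjecture for diffeomorphisms of three-manifolds. The second proves the Hunt--Ott conjecture for generic Axiom A diffeomorphisms. The proof rests on a dispersion condition for asymptotic orbits.
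\end{abstract}

\section{Introduction}

Let $T$ be a diffeomorphism of a closed manifold $M$ and let $f:M\to\R$ be continuous. The largest time average of $f$ is
\[
\beta(f)=\max\Big\{\int f\,d\nu:\ \nu\text{ is a $T$-invariant probability}\Big\},
\]
and the measures attaining it are called \emph{maximizing}. On the basis of numerical experiments, Hunt and Ott \cite{HO} conjectured that, for a typical chaotic system and a typical family of smooth observables, almost every parameter has a maximizing measure carried by a periodic orbit. Yuan and Hunt \cite{YH} stated a topological version: for every Axiom A or expanding system, a generic smooth observable has this property. See \cite{Bochi} for a survey.

This paper treats both conjectures for Axiom A diffeomorphisms in high regularity. We call $f\in C^1(M)$ \emph{locked} if one periodic orbit carries the unique maximizing measure of every function that is $C^1$-close to $f$. The locked functions form a $C^1$-open cone $\cL(T)$.

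In low regularity the topological problem is solved. Contreras \cite{Con} treated Lipschitz observables over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} treated H\"older, Lipschitz and $C^1$ observables over uniformly hyperbolic systems. Hao, Huang, Jenkinson and Li \cite{HHJL} let the map vary together with the observable in these classes. For the probabilistic problem, see \cite{BZ} and the recent preprint \cite{HKL}. The method of \cite{Con,HLMXZ} penalizes the distance to a long periodic orbit, and this perturbation is not small in $C^2$. For $r\ge2$, the closest result we know is due to Gao, Shen and Zhang \cite{GSZ}. They prove both statements for analytic and for generic smooth expanding maps of the circle, with arguments that use the dimension of the circle. We know of no result in the literature for diffeomorphisms with $r\geq 2$.

Our starting point is the \emph{derivative dispersion} of Galli, Passaglia and Ulliana \cite{GPU}, which develops the transversality of \cite{Tsujii,AGT}. In a solenoid, the slopes of the unstable curves attached to different pasts typically do not accumulate in a thin slab around a hyperplane. This is proved by perturbing along one past, covering the possible configurations by a net, and applying the Borel--Cantelli lemma. (Tsujii's form of this argument is also used in \cite{GSZ}.) We run this scheme twice.

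The first use concerns the observable. The difference of two slopes is the infinitesimal form of an alternating Birkhoff sum over a \emph{rectangle}, that is, over the four orbits made of two pasts and two futures. We show that a typical observable avoids thin slabs around the kernels of these sums. The second use concerns the dynamics. We ask that two orbits of a linearly recurrent set, with different pasts and the same future, do not lie on one strong stable manifold. This is the \emph{dispersion condition}, or \emph{$(\bD)$-condition}, defined in section \ref{sec:setting}. It takes the place of conformality.

\begin{letterthm}\label{thm:A}
Let $T$ be a $C^2$ Axiom A diffeomorphism satisfying the $(\bD)$-condition. There is a compactly supported probability $\mathbb P$ on $C^\infty(M)$ such that, for every $f\in C^2(M)$,
\[
f+g\in\cL(T)\quad\text{for $\mathbb P$-almost every }g.
\]
For every $r\in\{2,3,\dots,\infty\}$, the locked functions are open, dense and prevalent \cite{HSY} in $C^r(M)$. Moreover, in a generic $C^r$ family $(f_t)_{t\in[0,1]^m}$, almost every $f_t$ is locked.
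\end{letterthm}

\begin{letterthm}\label{thm:B}
A $C^2$ Axiom A diffeomorphism satisfies the $(\bD)$-condition if each of its basic sets has stable or unstable dimension at most one. In particular, the conclusions of Theorem \ref{thm:A} hold for every $C^2$ Axiom A diffeomorphism of a three-manifold.
\end{letterthm}

Let $\mathcal A^q$ be the open set of $C^q$ Axiom A diffeomorphisms of $M$ without cycles. It contains the Anosov diffeomorphisms.

\begin{letterthm}\label{thm:C}
Let $M$ have any dimension and let $q,r\in\{2,3,\dots,\infty\}$. The $(\bD)$-condition holds on a residual subset of $\mathcal A^q$, and on a residual subset of the volume preserving $C^q$ Anosov diffeomorphisms. The pairs $(T,f)$ with $f\in\cL(T)$ are open and dense in $\mathcal A^q\times C^r(M)$.
\end{letterthm}

Theorems \ref{thm:A} and \ref{thm:B} hold, with the same proofs, when one maximizes over the measures on a single basic set.

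\begin{example}
The conclusions of Theorem \ref{thm:A} hold for every $C^2$ Anosov diffeomorphism of $\mathbb T^3$. They also hold on every Smale--Williams attractor over the circle, with fibers of any dimension and any fiber contraction.
\end{example}

We do not prove the Yuan--Hunt conjecture for \emph{every} Axiom A diffeomorphism in dimension four or more. We also do not address the distribution of the optimal period, which is discussed in \cite{HO}.

\paragraph{Structure of the Paper} Section \ref{sec:setting} contains the definitions and states Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}. Section \ref{sec:intro} derives the results above from them. Section \ref{sec:random} gives the almost sure properties of a random observable. In section \ref{sec:rigid} we show that a non-periodic maximizing measure lives on a linearly recurrent subshift with rational word frequencies. Section \ref{sec:geometry} describes the hyperbolic geometry near such a set, and section \ref{sec:thm2} excludes it under dispersion. Section \ref{sec:generic} proves that dispersion is generic.

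\section{Setting and Results}\label{sec:setting}

Throughout, $T$ is a $C^2$ diffeomorphism and $\Lambda$ is a finite disjoint union of basic sets. All invariant measures are probabilities on $\Lambda$, and we write $\nu(f)=\int f\,d\nu$. Constants $C,c>0$ and H\"older exponents $\alpha$ may change from line to line.

\subsection{Hyperbolic Setting}

We use shadowing, local product structure and structural stability as in \cite{KH}. Fix an adapted metric and $\lambda\in(0,1)$ such that $T$ contracts local stable manifolds, and $T^{-1}$ contracts local unstable manifolds, by the factor $\lambda$. There is $\delta_0>0$ with the following two properties. Orbits in $\Lambda$ that are $\delta_0$-close for $|j|\le n$ are $C\lambda^n$-close at time $0$. For $a,b\in\Lambda$ with $d(a,b)\le\delta_0$, the point
\[
[a,b]=W^u_{\rm loc}(a)\cap W^s_{\rm loc}(b)\in\Lambda
\]
is defined and is a H\"older function of $(a,b)$. It has the past of $a$ and the future of $b$. The \emph{rectangle functional} is
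\[
R_{a,b}(g)=\sum_{j\in\Z}\Big(g(T^ja)+g(T^jb)-g(T^j[a,b])-g(T^j[b,a])\Big).
\]
It converges for H\"older $g$ and vanishes on constants and H\"older coboundaries.

We use two known results.

\paragraph{Sub-actions \cite{Bousch,STY}.} For every Lipschitz $F$ there is a H\"older $u$ on $\Lambda$ with
\[
\bar F:=\beta(F)-F+u\circ T-u\ge0 .
\]
Thus the \emph{defect} $D(\nu)=\beta(F)-\nu(F)$ equals $\nu(\bar F)$, and $\bar F$ vanishes on the support of every maximizing measure.

\paragraph{Periodic approximation \cite{BQ}.} Let $K\subset\Lambda$ be non-empty, compact and invariant, and let $\tau>0$. For all large $N$, some periodic orbit of period at most $N$ lies in the $N^{-\tau}$-neighborhood of $K$. The symbolic statement passes to $\Lambda$ through a Markov coding; see also \cite{BGa}.

\subsection{Linear Recurrence and Dispersion}

For a minimal subshift $X$, an \emph{$n$-word} is a word of length $n$ that occurs in $X$, and $p(n)$ is the number of $n$-words. The \emph{Rauzy graph} $G_n$ has the $n$-words as vertices and the $(n+1)$-words as edges. The subshift is \emph{linearly recurrent} if, for some $L$ and all $n$, every $Ln$-word contains every $n$-word. It is then uniquely ergodic \cite{Durand}.

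\begin{definition}
An infinite minimal subshift with invariant measure $\mu$ is \emph{rigid} if there is an integer $H\ge2$ with the following property. For all large $n$, every closed path in $G_{Hn}$, read as a periodic sequence, contains each $n$-word $w$ with frequency exactly $\mu[w]$.
\end{definition}

Rigidity alone is not contradictory: compare the substitutions with one-dimensional first rational cohomology in \cite{BBJS}.

A \emph{linearly recurrent set} is an infinite compact invariant set $K\subset\Lambda$ on which $T$ is conjugate to a linearly recurrent subshift. The \emph{exponents of $K$} are the Lyapunov exponents of its invariant measure. We denote the largest negative one by $-\chi$, so that $e^{-\chi}\le\lambda$.

\begin{definition}[Dispersion]
A linearly recurrent set $K$ is \emph{dispersive for $T$} if all $y\ne y'$ in $K$ with $d(T^jy,T^jy')\to0$ satisfy
\[
\liminf_{j\to+\infty}\frac1j\log d(T^jy,T^jy')\ge-\chi .
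\]
The map $T$ satisfies the \emph{$(\bD)$-condition} if each linearly recurrent set is dispersive for $T$ or for $T^{-1}$.
\end{definition}

\subsection{Random Observables}

For each periodic orbit $O$, with invariant measure $\mu_O$, fix a smooth $\phi_O\ge0$ that vanishes on $O$ and equals $1$ outside a small neighborhood of $O$. The following locking criterion is of a standard kind; compare \cite{YH,GSZ}.

\begin{lemma}\label{lem:lock}
Suppose that $\mu_O$ maximizes $F+t\phi_O$ for some $t>0$, and let $0<\alpha\le1$. Then $\mu_O$ is the unique maximizing measure of $F+h$ whenever $\|h\|_{C^\alpha(\Lambda)}$ is small enough.
\end{lemma}

\begin{proof}
By assumption, $\mu_O(F)-\nu(F)\ge t\nu(\phi_O)$ for every invariant $\nu$. Hyperbolicity of $O$ gives
\[
d(x,O)^\alpha\le C\sum_{j\in\Z}\lambda^{\alpha|j|}\phi_O(T^jx),\qquad x\in\Lambda.
\]
In particular $\nu(\phi_O)>0$ if $\nu\ne\mu_O$. Subtracting from $h$ a constant and a coboundary of norm at most $C\|h\|_{C^\alpha}$, we may assume that $h=0$ on $O$. Then $|\nu(h)-\mu_O(h)|\le C\|h\|_{C^\alpha}\nu(\phi_O)$, and the lemma follows.
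\end{proof}

Fix an integer $l\ge2$. Let $(e_i)_{i\ge1}$ be an orthonormal basis of Laplace eigenfunctions, ordered by eigenvalue. Let $(\psi_i)$ enumerate the functions $a\,i^{-b}e_i$, together with a positive multiple of each $\phi_O$. Since $\|e_i\|_{C^l}$ grows polynomially, we can choose the coefficients so that $\sum_i\|\psi_i\|_{C^l}\le2^{-l}$. For $\xi\in C^1(M)^*$ put $\|\xi\|_*=\sup_i|\xi(\psi_i)|$. Expansion in eigenfunctions gives an integer $l'$ such that
\begin{equation}\label{eq:dual}
|\xi(h)|\le C\|h\|_{C^{l'}}\|\xi\|_*\qquad\text{for all }h\in C^\infty(M).
\end{equation}
Given $f\in C^{1,1}(M)$, we consider
\begin{equation}\label{eq:F}
F=f+\sum_i\omega_i\psi_i,
\end{equation}
where the $\omega_i$ are independent and uniformly distributed on $[-1,1]$.

\subsection{Main Results}

The first result needs no dispersion.

\begin{theorem}\label{thm:1}
For every $f\in C^{1,1}(M)$, almost surely $F$ has a unique maximizing measure $\mu$, and one of the following holds.
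\begin{enumerate}
\item $F$ is locked.
\item $K=\supp\mu$ is a linearly recurrent set, and every sufficiently fine clopen partition of $K$ conjugates $T|_K$ to a rigid subshift.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:2}
For every $f\in C^{1,1}(M)$, there is probability zero that the second alternative holds with $K$ dispersive for $T$ or for $T^{-1}$.
\end{theorem}

\begin{theorem}\label{thm:3}
We have the following.
\begin{enumerate}
\item A linearly recurrent set whose negative exponents are all equal is dispersive for $T$.
\item Let $2\le q\le\infty$. For $T$ in a residual subset of $\mathcal A^q$, every linearly recurrent set is dispersive for $T$. The same holds among volume preserving $C^q$ Anosov diffeomorphisms.
\end{enumerate}
\end{theorem}

\section{Proof of the Statements in the Introduction}\label{sec:intro}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorems \ref{thm:1} and \ref{thm:2}, the function \eqref{eq:F} is almost surely locked, for every $l$ and every $f\in C^{1,1}$. We claim that some finite truncation $g_l=\sum_{i\le N}\omega_i\psi_i$ satisfies
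\[
\operatorname{Prob}\big(f+g_l\in\cL(T)\big)\ge1-1/l\qquad\text{whenever }\|f\|_{C^{1,1}}\le l .
\]
Otherwise each $N$ has a counterexample $f_N$. A subsequence converges in $C^1$ to some $f\in C^{1,1}$. Since $\cL(T)$ is $C^1$-open, Fatou's lemma shows that the corresponding probabilities tend to $1$, a contradiction.

Take the $g_l$ independent, and let $\mathbb P$ be the law of $g=\sum_{l\ge2}g_l$. Each $g_l$ is smooth and $\|g_l\|_{C^l}\le2^{-l}$, so $\mathbb P$ has compact support in $C^\infty(M)$. Fix $f\in C^2$ and condition on all the terms except $g_l$. For large $l$ this shows that $f+g$ is locked with probability at least $1-1/l$. Hence the probability is one, which gives prevalence.

Applying this to $f/\eps$ shows that $f+\eps g$ is almost surely locked, which gives density. Openness is part of the definition. Finally, the measure of $\{t:f_t\in\cL(T)\}$ is a lower semicontinuous function of the family. By Fubini's theorem it equals $1$ for the family $(f_t+\eps g)$, for almost every $g$. So it equals $1$ on a dense $G_\delta$ set of families.
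\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:B} and \ref{thm:C}]
A basic set with trivial stable or unstable bundle is finite. Thus Theorem \ref{thm:B} follows from Theorem \ref{thm:3}(1), applied to $T$ or to $T^{-1}$.

The genericity in Theorem \ref{thm:C} is Theorem \ref{thm:3}(2), and the density of the locked pairs then follows from Theorem \ref{thm:A}. For openness, let $f$ be locked on $O$ for $T$, so that Lemma \ref{lem:lock} applies to $f$. For $T'$ near $T$ there is a conjugacy $h_{T'}$ between the non-wandering sets. It is uniformly H\"older and tends uniformly to the identity as $T'\to T$. By interpolation, $f'\circ h_{T'}\to f$ in some H\"older norm as $(T',f')\to(T,f)$ in $C^1$. By Lemma \ref{lem:lock}, $f'$ is locked for $T'$.
\end{proof}

\section{Almost Sure Properties of the Observable}\label{sec:random}

Let $d_n(x,y)=\max_{0\le j<n}d(T^jx,T^jy)$. A compact invariant set $K\subset\Lambda$ is \emph{$L$-recurrent} if, for all $n\ge1$ and $x,y\in K$, there is $0\le j\le Ln$ with $d_n(x,T^jy)\le\delta_0/4$. Every linearly recurrent set is $L$-recurrent for some integer $L$. Let $Z_L$ be the closure of the union of all $L$-recurrent sets.

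\begin{lemma}\label{lem:Z}
The set $Z_L$ has upper box dimension zero.
\end{lemma}

\begin{proof}
Fix $m$ and a finite set $E\subset\Lambda$ that is $\delta_0/4$-dense for $d_m$. Each $L$-recurrent set lies within $d_m$-distance $\delta_0/2$ of a subset of $E$ with at most $Lm+1$ elements. So the union of these sets is covered by $2^{\#E}(Lm+1)^{2i}$ sets of $d_{2im}$-diameter at most $\delta_0$. Their images under $T^{im}$ still cover it, and they have diameter at most $C\lambda^{im}$. The dimension is therefore at most $2\log(Lm+1)/(m|\log\lambda|)$, for every $m$.
\end{proof}

Part (b) of the next proposition is the slab argument of \cite{Tsujii,GPU}, applied to rectangles.

\begin{proposition}\label{prop:as}
Almost surely, $F$ has the following properties.
\begin{enumerate}
\item[(a)] It has a unique maximizing measure $\mu$, and $\|\nu-\mu\|_*\le CD(\nu)^{1/3}$ for all invariant $\nu$.
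\item[(b)] For all $L$ and $\eps>0$ there is $c>0$ such that $|R_{a,b}(F)|\ge c\|R_{a,b}\|_*^{1+\eps}$ for all $a,b\in Z_L$ with $d(a,b)\le\delta_0$.
\item[(c)] If $\mu$ is periodic, then $F$ is locked.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\Delta_i(t)=\beta(F+t\psi_i)+\beta(F-t\psi_i)-2\beta(F)\geq 0$. As a function of $\omega_i\in\R$, the quantity $\beta(F)$ is convex and $\|\psi_i\|_\infty$-Lipschitz. Its second derivative thus has mass at most $2\|\psi_i\|_\infty$, so $\int_\R\Delta_i(t)\,d\omega_i\le2\|\psi_i\|_\infty t^2$. Hence $\sum_i\Delta_i(t)$ has expectation at most $t^2$. By Borel--Cantelli along $t=2^{-j}$ and monotonicity in $t$, almost surely $\sum_i\Delta_i(t)\le Ct^{3/2}$ for $0<t\le1$.

If $\mu$ is maximizing and $\nu$ is invariant, then
\[
\beta(F\pm t\psi_i)\ge\beta(F)-D(\nu)\pm t\nu(\psi_i),\qquad
\beta(F\mp t\psi_i)\ge\beta(F)\mp t\mu(\psi_i).
\]
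Adding these gives $t\|\nu-\mu\|_*\le D(\nu)+Ct^{3/2}$. Optimizing in $t$ proves the estimate, and uniqueness follows from \eqref{eq:dual}.

(b) The terms of $R_{a,b}$ with $|j|>n$ have total norm at most $C\lambda^n$ in $C^1(M)^*$. The sum of the other terms is a H\"older function of $(a,b)$, with constant at most $C^n$. So $(a,b)\mapsto R_{a,b}$ is H\"older, and by Lemma \ref{lem:Z} the functionals in (b) form a set of box dimension zero.

Let $\eps<1$. Among these functionals, those with $\|R\|_*\ge e^{-n}$ contain an $e^{-2n}$-net of cardinality $e^{o(n)}$. For each element of the net, the slab $|R(F)|\le Ce^{-(1+\eps)n}$ has probability $O(e^{-\eps n})$, as one sees by varying a single $\omega_i$. By Borel--Cantelli, almost surely and for all large $n$, the bound $\|R\|_*\ge e^{-n}$ implies $|R(F)|\ge e^{-(1+\eps)n}$. This gives (b).

(c) Fix $O$, and fix all coefficients except that of $\phi_O$. The values of this coefficient for which $\mu_O$ is maximizing form an interval, which is empty or unbounded below. Lemma \ref{lem:lock} applies except at its right endpoint. There are only countably many orbits $O$.
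\end{proof}

\section{Rigid Subshifts and Proof of Theorem \ref{thm:1}}\label{sec:rigid}

Let $P(n)$ be the greatest common divisor of the lengths of the closed paths in $G_n$. Then $P(n)$ divides $P(n+1)$. Two visits of a path in $G_n$ to the same vertex are at least $P(n)$ steps apart.

\begin{proposition}\label{prop:rigid}
A rigid subshift is linearly recurrent. Moreover, there is an integer $L$ such that for all $n\ge1$:
\begin{enumerate}
\item[(i)] $P(n)\ge n/L$, and every $n$-word has measure at most $L/n$;
\item[(ii)] the measures of the $n$-words are positive rationals with a common denominator at most $Ln$. In particular $p(n)\le Ln$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to consider large $n$. The graph $G_n$ is strongly connected, so its vertices fall into $P(n)$ cyclically ordered classes, each of measure $1/P(n)$. Rigidity gives $\mu[w]P(Hn)\in\Z$ for every $n$-word $w$. Hence
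\begin{equation}\label{eq:measure}
\frac1{P(Hn)}\le\mu[w]\le\frac1{P(n)},\qquad n<p(n)\le P(Hn).
\end{equation}
If $P(Hn)=P(n)$, each class would be a single word and the subshift would be finite. So $P(Hn)\ge2P(n)$.

Suppose that $N:=P(n)\ge Hn$. We claim that an $N$-word is determined by its prefix and suffix of length $Hn$. Two $N$-words with the same such prefix and suffix give paths in $G_{Hn}$ with equal lengths and endpoints. Close both by the same path. By rigidity, they have the same multiset of $n$-words at the positions $0,\dots,N-Hn$. The class of an $n$-word determines its position modulo $N$, and hence exactly. So the two words coincide.

The prefix determines the class of the suffix in $G_{Hn}$. By \eqref{eq:measure}, that class has at most $P(H^2n)/P(Hn)$ elements. Therefore
\begin{equation}\label{eq:PP}
P(P(n))\le p(N)\le P(H^2n)^2/P(Hn).
\end{equation}

Put $a_i=P(H^i)$ and $q_i=a_{i+1}/a_i$, so that $q_i\ge2$ for large $i$. Fix $j\ge4$ with $2^{j-2}\ge H^2$. Suppose that $a_i\ge H^{i+j}$ for some large $i$. Then \eqref{eq:PP} gives $a_{i+j}\le a_{i+2}q_{i+1}$, and so
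\[
q_{i+1}\ge q_{i+2}\cdots q_{i+j-1}\ge\max\{H^2,\,2q_{i+3}\}.
\]
It follows that $a_{i+2}\ge H^{i+2+j}$, and the argument repeats with $i+2$ in place of $i$. We get $q_{i+1}\ge2q_{i+3}\ge4q_{i+5}\ge\cdots$, which is impossible.

Thus $P(n)=O(n)$, and (i) and (ii) follow from \eqref{eq:measure}. Finally, a word of length $p(Hn)+Hn=O(n)$ contains a closed path of $G_{Hn}$, and therefore contains every $n$-word.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $F$ be as in Proposition \ref{prop:as}. Every invariant measure on $K=\supp\mu$ is maximizing. So $K$ is uniquely ergodic, and it is minimal because $\mu$ has full support in $K$. If $K$ is finite, then $F$ is locked. Assume that $K$ is infinite.

\emph{Zero entropy.} We use periodic approximation, as Morris does in \cite{Morris}. Fix $a>0$. Since $\bar F$ is H\"older and vanishes on $K$, Proposition \ref{prop:as}(a) gives periodic measures $\nu_N$ of period at most $N$ with $\|\nu_N-\mu\|_*=o(N^{-al'})$. Apply \eqref{eq:dual} to a cutoff at scale $N^{-a}$ around the periodic orbit. This shows that $N$ balls of radius $N^{-a}$ carry at least half of the mass of $\mu$. Katok's entropy formula \cite{Katok} gives $h(\mu)\le a^{-1}\log\Lip(T)$. As $a$ is arbitrary, $T|_K$ has zero topological entropy. Hence $K$ has box dimension zero and is totally disconnected.

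\emph{Coding.} A partition of $K$ into clopen sets of small diameter conjugates $T|_K$ to a subshift with $p(n)=e^{o(n)}$. Enlarge the elements slightly, keeping their closures disjoint. Then every orbit that stays near $K$ has an itinerary. Points with different itineraries of length $n$ are at distance at least $c\Lip(T)^{-n}$. So for each $n$-word $w$ there is a smooth function $\kappa_w$ with
\begin{equation}\label{eq:cutoff}
\|\kappa_w\|_{C^{l'}}\le C^n,
\end{equation}
which equals $1$ at points with itinerary $w$ and $0$ at points with any other itinerary of length $n$.

\emph{Rigidity.} A closed path in $G_{Hn}$ defines a periodic pseudo-orbit in $K$ with jumps at most $C\lambda^{Hn/2}$. Its shadowing orbit has the same itinerary, and its measure $\nu$ satisfies $D(\nu)\le C\lambda^{\alpha Hn/2}$. By Proposition \ref{prop:as}(a), \eqref{eq:dual} and \eqref{eq:cutoff}, we can fix $H$ so that $|\nu(\kappa_w)-\mu[w]|\le e^{-n}$ for all large $n$.

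For a simple cycle, the frequency $\nu(\kappa_w)$ is rational with denominator at most $p(Hn)=e^{o(n)}$. So all simple cycles give the same frequency. Every closed path is a sum of simple cycles, and the flow defined by $\mu$ on the edges of $G_{Hn}$ is a convex combination of normalized simple cycles. The common frequency is therefore $\mu[w]$. Proposition \ref{prop:rigid} completes the proof.
\end{proof}

\section{Geometry near a Linearly Recurrent Set}\label{sec:geometry}

In this section $K$ is a linearly recurrent set.

\subsection{Cones}

The first step below adapts to $DT$ an argument of Lenz \cite{Lenz} for locally constant cocycles.

\begin{lemma}\label{lem:cone}
Suppose that $\log\sigma$ is not an exponent of $K$. There is a continuous invariant splitting $T_KM=E^-\oplus E^+$, whose terms carry the exponents below and above $\log\sigma$. There is also a smooth chart identifying a neighborhood of $K$ with an open subset of $\R^{\dim E^-}\times\R^{\dim E^+}$, in which $Q(v)=|v^+|-|v^-|$ satisfies $\pm Q(v)\ge\frac34|v|$ on $E^\pm$, and
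\begin{equation}\label{eq:cone}
Q(\sB v)\ge\sigma Q(v)+c|v|
\end{equation}
for all vectors $v$ and all matrices $\sB$ within distance $c$ of $\{DT(x):x\in K\}$.
\end{lemma}

\begin{proof}
Fix $i$, let $\varphi_n=\log\|\wedge^iDT^n\|$, and let $\gamma$ be the sum of the $i$ largest exponents. Unique ergodicity gives $\max_K\varphi_n\le n\gamma+o(n)$ \cite{Furman}. Suppose that $\varphi_n(x)\le n(\gamma-\eps)$ for arbitrarily large $n$ and suitable $x\in K$. For a large constant $C$, the same bound holds, up to adding $1$, at every point with the same itinerary as $x$ on $[-Cn,Cn]$. By linear recurrence, every orbit in $K$ splits into such blocks of length $n$, separated by gaps with lengths between $n$ and $C'n$. Subadditivity gives $\gamma\le\gamma-\eps/(C'+1)+o(1)$, a contradiction. So $\varphi_n/n\to\gamma$ uniformly.

It follows that every singular value of $DT^n$ has a uniform exponential rate on $K$. A uniform exponential gap between consecutive singular values implies a dominated splitting of that index \cite{BGo}. We obtain $E^\pm$, constants $\sigma_-<\sigma<\sigma_+$, and a continuous inner product with $E^-\perp E^+$ in which $\|DT|_{E^-}\|\le\sigma_-$ and $\|DT^{-1}|_{E^+}\|\le\sigma_+^{-1}$.

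Since $K$ is totally disconnected, we can cover it by finitely many small open sets with disjoint closures. On each, choose a chart that is almost isometric along $K$ and sends $E^\pm$ almost to the coordinate subspaces. Translate the images to make them disjoint. The inequalities follow if the sets are small enough.
\end{proof}

Let $v_{j+1}=\sB_jv_j+\xi_j$, with $\sB_j$ as in the lemma. Summing \eqref{eq:cone} gives
\begin{equation}\label{eq:sum}
\sigma^{-n}Q(v_n)\ge Q(v_0)+\sum_{j<n}\sigma^{-j-1}\big(c|v_j|-2|\xi_j|\big).
\end{equation}
Inequality \eqref{eq:cone} remains true with $\theta\sigma$ and $c/2$ in place of $\sigma$ and $c$, for some $\theta<1$. Hence, when all $\xi_j$ vanish, an infinite sequence $(v_j)_{j\ge0}$ is of one of two kinds.
\begin{itemize}
\item \emph{Slow}: $Q(v_i)>0$ for some $i$. Then $|v_j|\ge\sigma^{j-i}Q(v_i)$ for all $j\ge i$.
\item \emph{Fast}: $Q(v_j)\le0$ for all $j$. Then $|v_j|\le C(\theta\sigma)^j|v_0|$.
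\end{itemize}
This applies to the difference of two nearby orbits close to $K$, with $\sB_j$ the average of $DT$ along the segment joining them. Taking $\sigma=e^{-\chi+\eps}$, for which $E^-=E^s$, we get
\begin{equation}\label{eq:stable}
d(T^jx,T^jz)\le C_\eps e^{-(\chi-\eps)j}\qquad\text{for }x\in K,\ z\in W^s_{\rm loc}(x),\ j\ge0.
\end{equation}

\subsection{Rectangles}

We now work in the chart given by $\sigma=1$. We code $K$ by a clopen partition whose elements are so small that the rectangles below stay in the region where \eqref{eq:cone} applies. Write $x_j$ for the letter of $T^jx$, and set $n(x,x')=\inf\{j\ge0:x_j\ne x'_j\}$. Choose a point $o(a)$ in each element $a$ of the partition, and define
\[
\rho(x,x')=e^{-\chi n(x,x')}+\big|[o(x_0),x]-[o(x'_0),x']\big|.
\]
This depends only on the forward itineraries, and it is a metric on the one-sided subshift $X^+$. It satisfies
\begin{equation}\label{eq:rho}
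e^{-\chi n(x,x')}\le\rho(x,x')\le C\lambda^{n(x,x')}.
\end{equation}

Let $x,x',y,y'\in K$ have the same letter at time $0$, and let $n=n(x,x')<\infty$. The rectangle with pasts $y,y'$ and futures $x,x'$ has unstable sides ($j\le n$) and stable sides ($j\ge0$)
\begin{align*}
u_j&=T^j[y,x']-T^j[y,x],& u'_j&=T^j[y',x']-T^j[y',x],\\
s_j&=T^j[y',x]-T^j[y,x],& s'_j&=T^j[y',x']-T^j[y,x'].
\end{align*}
For $0\le j\le n$, put $b_j=u'_j-u_j=s'_j-s_j$.

\begin{lemma}\label{lem:rect}
For every small $\eps>0$ the following hold.
\begin{enumerate}
\item[(i)] The numbers $|u_0|+e^{-\chi n}$, $|u'_0|+e^{-\chi n}$ and $\rho(x,x')$ agree up to factors $C_\eps e^{\eps n}$.
\item[(ii)] $\sum_{j=0}^n(|b_j|+|s_j||u_j|)\le C_\eps\rho(x,x')^{1-\eps}$.
\item[(iii)] $|R_{[y,x],[y',x']}(g)|\le C_\eps\|g\|_{C^{1,1}}\,\rho(x,x')^{1-\eps}$.
\item[(iv)] $\rho(x,x')\le C_\eps\lambda^{j/2}\rho(T^jx,T^jx')^{1-\eps}$ for $0\le j<n$.
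\end{enumerate}
\end{lemma}

Parts (iii) and (iv) are also true, trivially, when $n=\infty$.

\begin{proof}
Put $w=|u_0|+e^{-\chi n}$. At time $j\in[0,n]$ the corners are within $C\lambda^{\min(j,n-j)}$ of $T^jx$. After discarding boundedly many steps at each end, we can apply \eqref{eq:sum} to the unstable side, in the chart for $\sigma=e^{\chi+\eps}$. This gives $|u_j|\le C_\eps e^{(\chi+\eps)j}w$. Together with \eqref{eq:stable},
\[
|s_j||u_j|\le C_\eps e^{2\eps n}w,\qquad |s_n|+|s'_n|\le C_\eps e^{\eps n}w .
\]

Since $T$ is $C^2$, we have $b_{j+1}=\sB_jb_j+O(|s_j||u_j|)$. Use \eqref{eq:sum} with $\sigma=1$. The vector $u'_0$ is almost parallel to $E^u$, so $Q(u'_0)\ge0$ and $Q(b_0)\ge-2|u_0|$. Also $Q(b_n)\le|b_n|\le|s_n|+|s'_n|$. Therefore
\[
\sum_{j=0}^n|b_j|\le C\Big(|u_0|+|s_n|+|s'_n|+\sum_{j<n}|s_j||u_j|\Big)\le C_\eps e^{3\eps n}w .
\]
In particular $|u'_0|\le C_\eps e^{3\eps n}w$. Exchanging $y$ and $y'$, and then taking $y'=o(x_0)$, proves (i) after renaming $\eps$. By \eqref{eq:rho}, a factor $e^{\eps n}$ is at most $C\rho(x,x')^{-C\eps}$, so (ii) follows.

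In (iii), the term of index $j\in[0,n]$ is at most $C\|g\|_{C^{1,1}}(|b_j|+|s_j||u_j|)$. The terms with $j<0$ are controlled by the unstable sides and those with $j>n$ by the stable sides, and both decay geometrically. For (iv), take $y=x$, note that $|u_0|+e^{-\chi n}\le C\lambda^j(|u_j|+e^{-\chi(n-j)})$, and apply (i) at times $0$ and $j$.
\end{proof}

A \emph{$k$-fork} is an ordered pair $(x,x')\in K^2$ with $x_{-1}\ne x'_{-1}$ and $n(x,x')\ge k$. Its \emph{type} is the pair of words $(x_{[-k,k)},x'_{[-k,k)})$.

\begin{lemma}\label{lem:slow}
Suppose that $K$ is dispersive for $T$. For every small $\eps>0$ there are $k$ and $c>0$ such that every $k$-fork satisfies
\[
d(T^jx,T^j[x',x])\ge c\,e^{-(\chi+\eps)j}\qquad\text{for all }j\ge0.
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $k\to\infty$ and $c\to0$, converging to a pair $(y,y')$. Then $y\ne y'$, the two points have the same future, and $[x',x]\to y'$. By dispersion, the difference of their orbits is slow for $\sigma=e^{-\chi-\eps}$. So $Q$ is positive on it at some large time. This persists for nearby pairs and gives a uniform constant $c$, a contradiction.
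\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

Let $F$ satisfy Proposition \ref{prop:as} and the second alternative of Theorem \ref{thm:1}. Time reversal preserves rigidity, the maximizing measure and the rectangle functionals. So we assume that $K$ is dispersive for $T$ and look for a contradiction. We use the coding of section \ref{sec:geometry} and the constant $L$ of Proposition \ref{prop:rigid}.

\subsection{Separation of Forks}

The next statement says that the type of a fork almost determines its future. It plays the role that the finiteness of branching points has in \cite{GSZ}.

\begin{proposition}\label{prop:sep}
Fix $A>0$. For all large $k$, any two $k$-forks $(x,x')$ and $(z,z')$ of the same type satisfy
\[
\rho(x,z)\le e^k\max\{\rho(x,x'),\ \rho(z,z'),\ e^{-Ak}\}.
\]
\end{proposition}

\begin{proof}
Suppose that this fails along a sequence $k\to\infty$, and write $a\lesssim b$ for $a\le e^{o(k)}b$. Put $w=\rho(x,z')$, $n=n(x,z')$ and $R=R_{x,z'}$. The triangle inequality and \eqref{eq:rho} give
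\[
w\ge e^{-Ak},\qquad k\le n=O(k),\qquad \rho(x,z),\rho(x',z')\le2w,\qquad \rho(x,x'),\rho(z,z')\le2e^{-k}w .
\]
We prove that $|R(F)|\le e^{-ck}w$ and $\|R\|_*\gtrsim w$. These two bounds contradict Proposition \ref{prop:as}(b).

\emph{Upper bound.} Let $\cC(a)=\sum_{j\in\Z}\bar F(T^ja)\ge0$. This vanishes on $K$ and is finite on brackets of points of $K$. For such points $a,b$,
\[
R_{a,b}(F)=\cC([a,b])+\cC([b,a])-\cC(a)-\cC(b).
\]
In particular $R(F)=\cC([z',x])+\cC([x,z'])$, and $\cC([a,b])\le R_{a,b}(F)$ for $a,b\in K$. Taking $a=[z',x]$ and $b=x'$ in the identity, we obtain
\[
\cC([z',x])\le R_{z',x'}(F)+R_{x',x}(F)+|R_{[z',x],x'}(F)| .
\]
The last two rectangles have futures $x$ and $x'$. By Lemma \ref{lem:rect}(iii), they contribute $\lesssim e^{-k}w$. The points $z'$ and $x'$ agree on $[-k,k)$. Applying (iii) at time $-k$ and then (iv) gives $R_{z',x'}(F)\le e^{-ck}w$. The same argument, with $z$ as the intermediate point, bounds $\cC([x,z'])$.

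\emph{Lower bound.} Consider the sides of $R$, whose pasts and futures are both given by $x,z'$. The pair $(x,z')$ is a $k$-fork, so Lemma \ref{lem:slow} gives $|s_n|\gtrsim e^{-\chi n}$. By Lemma \ref{lem:rect}(i), $\max\{|s_n|,|u_0|\}\gtrsim w$.

Fix $\delta\in(0,1/2)$ and put $m=\lfloor\delta k\rfloor$. Then either a stable side at time $n-m$, or an unstable side at time $m-1$, has length $\gtrsim\lambda^{-m}w$. The rest of the argument is symmetric under time reversal, so we treat the first case. Put $t=n-m$, and let $S\gtrsim\lambda^{-m}w$ be the length of the longer stable side at time $t$.

The orbits of the four corners stay within $C\lambda^{n/2}$ of $K$, so they have itineraries. Let $W$ be the itinerary of the longer stable side on $[t,n]$. Set $g=\kappa_W\ell$, where $\kappa_W$ is as in \eqref{eq:cutoff} and $\ell$ is a linear form of norm one in the chart that takes the value $S$ on this side. We extend $\ell$ to $M$ by a fixed cutoff. The terms of $R(g)$ are as follows.
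\begin{itemize}
\item At $j=t$, only the chosen side has itinerary $W$, because the two futures differ at time $n$. The term is $\pm S$.
\item For $j>t$, a non-zero term requires the $m$-word seen on $[t,n)$ to occur again at $j$, in $x$ or in $z'$. Then $j-t\ge m/L$. These terms add up to at most $C\lambda^{m/L}S$.
\item For $0\le j<t$, the four corners have the same itinerary on $[j,j+m]$. The term is at most $|b_j|$.
\item For $j<0$, the two ends of each unstable side have the same itinerary on $[j,j+m]$. The term is at most $|u_j|+|u'_j|$.
\end{itemize}
By Lemma \ref{lem:rect}, the last two groups add up to $\lesssim w$. Hence $|R(g)|\ge S/2\ge w$ for large $k$. By \eqref{eq:dual} and \eqref{eq:cutoff}, $\|R\|_*\ge C^{-\delta k}w$. Since $\delta$ is arbitrary, $\|R\|_*\gtrsim w$.
\end{proof}

\subsection{Conclusion of the Proof}

We show that the measure of a long word is an integer combination of measures of much shorter words. This will contradict Proposition \ref{prop:rigid}. We work on $X^+$ and denote its shift by $T$.

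\paragraph{Choice of scales.} Since $p(k)\le Lk$, we have $p(k+1)-p(k)\le2L$ for infinitely many $k$. For such $k$, at most $2L$ words of length $k$ can be preceded by two different letters. By Proposition \ref{prop:rigid}, a $k$-word has at most $2L^2$ extensions by $k$ letters to the left. So there are at most $J=8L^5$ types of $k$-forks.

By \eqref{eq:rho}, there is an integer $a\ge1$ such that $\rho(x,x')\ge e^{-a\,n(x,x')}$ always, and $\rho(x,x')\le e^{-n(x,x')/a}$ when $n(x,x')$ is large. Fix an integer $B$, large in terms of $a,L,J,\lambda$, and put $A=B^{J^2+2}$. Then take $k$ as above and very large.

In each type choose a fork $(z,z')$ that minimizes $\rho(z,z')$, and call $z_{[-1,\infty)}\in X^+$ its \emph{junction}. There are fewer than $J^2$ pairs of distinct junctions. So we can choose $n=B^ik$, with $1\le i\le J^2$, such that
\begin{equation}\label{eq:gap}
\text{junctions with the same first $n$ letters have the same first $Bn$ letters.}
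\end{equation}
Put $n_1=3a^2n$, $N=2L^2n_1$ and $\eta_0=e^{-2aN}$. For large $B$, we have $\eta_0>e^{-Bn/a}$ and $\eta_0>e^{2k-Ak}$.

For large $k$, Lemma \ref{lem:rect}(iv) gives
\begin{equation}\label{eq:regular}
\rho(y,y')\le e^k\lambda^{j/2}\max\{\rho(T^jy,T^jy'),e^{-Ak}\}\qquad\text{for }j<n(y,y').
\end{equation}
Now suppose that $y_0\ne y'_0$ and $n(Ty,Ty')\ge k$. Extend $(Ty,Ty')$ to a $k$-fork, and let $\zeta$ be the junction of its type. Proposition \ref{prop:sep} and \eqref{eq:regular} give
\begin{equation}\label{eq:singular}
\rho(y,\zeta)\le e^{2k}\max\{\rho(Ty,Ty'),e^{-Ak}\}.
\end{equation}
The same holds for $y'$, with the junction of the reversed pair.

\paragraph{Pushing functions forward.} For $g:X^+\to\Z$, let
\[
\sep(g)=\inf\{\rho(x,x'):g(x)\ne g(x')\}.
\]
Suppose that $\sep(g)\ge\eta_0$. Then $g$ depends only on the first $Bn$ letters. By \eqref{eq:gap}, there is an integer-valued function $\bar g$ of the first $n$ letters that equals $g$ at every junction. If $y\ne y'$ and $Ty=Ty'$, then \eqref{eq:singular} shows that $g-\bar g$ vanishes at both points. We can therefore define $g^+:X^+\to\Z$ by
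\[
g^+\circ T=g-\bar g .
\]

Suppose that $g^+(x)\ne g^+(x')$ and $\rho(x,x')<e^{-an-2k}$. Choose preimages $y,y'$ of $x,x'$. We obtain a pair separated by $g$ in one of two ways.
\begin{itemize}
\item \emph{Regular step.} If $y_0=y'_0$, then $\bar g(y)=\bar g(y')$, so $g(y)\ne g(y')$.
\item \emph{Singular step.} If $y_0\ne y'_0$, then $g-\bar g$ is non-zero at one of the two points, say at $y$. The junction $\zeta$ in \eqref{eq:singular} has the same first $n$ letters as $y$. Hence $g(y)\ne g(\zeta)$.
\end{itemize}
The new pair is at distance at least $\eta_0$. So the term $e^{-Ak}$ can be dropped whenever \eqref{eq:regular} or \eqref{eq:singular} is used to bound it.

\paragraph{Iteration.} Let $g_0$ be the indicator of an $N$-word, so that $\sep(g_0)\ge e^{-aN}$, and put $g_{i+1}=g_i^+$. We prove by induction that
\begin{equation}\label{eq:induction}
\sep(g_i)\ge\min\{e^{-2an},\ \lambda^{-i/4}e^{-n/2-aN}\}.
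\end{equation}
The right side is at least $\eta_0$, so this also shows that all the $g_i$ are defined.

Take a pair separated by $g_i$, at distance $\eta<e^{-2an}$, and pull it back step by step as above. As long as this is possible, the two points of each pair share their first $n$ letters. These $n$-words trace a path in $G_n$ backwards. Each singular step lands on the $n$-word of a junction, and $P(n)\ge n/L$. So the number $h$ of singular steps among the first $j$ steps is at most $J(1+jL/n)$.

Apply \eqref{eq:singular} to each singular step, and \eqref{eq:regular} to each maximal run of regular steps. The distance after $j$ steps is at most
\[
e^{4k(h+1)}\lambda^{j/2}\eta\le e^{n/2}\lambda^{j/4}\eta,
\]
because $k\le n/B$ and $B$ is large. This stays below $e^{-an-2k}$, so the procedure continues until $j=i$. It ends with a pair separated by $g_0$, which proves \eqref{eq:induction}.

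For large $i$ we get $\sep(g_i)\ge e^{-2an}$, so $g_i$ depends only on the first $n_1$ letters. By invariance,
\[
\mu(g_0)=\mu(g_i)+\sum_{j<i}\mu(\bar g_j).
\]
The right side is an integer combination of measures of $n_1$-words. Since $\mu(g_0)>0$, Proposition \ref{prop:rigid}(ii) gives $\mu(g_0)\ge1/(Ln_1)$. But part (i) gives $\mu(g_0)\le L/N=1/(2Ln_1)$. This contradiction proves Theorem \ref{thm:2}. \qed

\section{Genericity of the $(\bD)$-Condition}\label{sec:generic}

We prove Theorem \ref{thm:3}. For part (1), apply Lemma \ref{lem:cone} with $\sigma=e^{-\chi-\eps}$. Then $E^-=0$, so every non-zero sequence of differences is slow, and $K$ is dispersive.

For part (2), we first show that a perturbation near one point of an asymptotic pair moves that point off the strong stable manifold of the other. This is the analogue of the generic families of \cite{Tsujii,GPU}. We then use Lemma \ref{lem:Z} to treat all nearby pairs at once.

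\subsection{Localization}

Fix $T_0\in\mathcal A^q$ and a neighborhood $\mathcal U$ on which there are conjugacies $h_T:\Lambda_{T_0}\to\Lambda_T$ that are continuous in $T$ and uniformly H\"older. The sets $Z_L$ are those of $T_0$. Suppose that $T\in\mathcal U$ has a linearly recurrent set that is not dispersive. Write it as $h_T(K)$, with $K\subset Z_L$. There are distinct points $y,y'\in K$ on one local stable manifold, and a rational $\sigma$ with $\log\sigma$ not an exponent of $h_T(K)$, such that
\[
\liminf_{j\to\infty}\frac1j\log d(T^jh_Ty,T^jh_Ty')<\log\sigma<-\chi .
\]
For fixed $L$ and $\sigma$, the quadruples $(T,K,y,y')$ of this kind form a second countable space, where $K$ varies in the Hausdorff topology. It suffices to show that each quadruple has a neighborhood whose projection to $\mathcal U$ is nowhere dense.

Fix $(T_*,K_*,y_*,y'_*)$, and identify $\Lambda_{T_0}$ with $\Lambda_{T_*}$ by the bi-H\"older map $h_{T_*}$. Take the chart and the function $Q$ of Lemma \ref{lem:cone}. We choose in turn a large integer $m$, a small $\delta$, and then a small $\eta$ and a small neighborhood $\mathcal V$ of $T_*$. The constants $C$ below do not depend on these choices.

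Replace all pairs by the same forward iterate, so that $\delta=|y_*-y'_*|$ is as small as we wish. The set $K_*$ has no periodic points. So we may assume that all the points $T_*^jy_*$ with $0<|j|\le m$ are at distance at least $\sqrt\delta$ from $y_*$.

Let $\mathcal P$ be the compact set of pairs $(y,y')\in Z_L^2$ that are within $\eta$ of $(y_*,y'_*)$, lie on one local stable manifold, and are such that the orbit of $y$ stays within $\eta$ of $K_*$. For $T\in\mathcal V$ and $(y,y')\in\mathcal P$, put
\[
v_j=T^jh_Ty'-T^jh_Ty .
\]
Then $|v_j|\le C\delta$ and $v_{j+1}=\sB_jv_j$, with $\sB_j$ as in Lemma \ref{lem:cone}. Let $\mathcal F$ be the set of $T\in\mathcal V$ for which some pair in $\mathcal P$ gives a fast sequence. It is closed in $\mathcal V$, and it contains the projection of a neighborhood of our quadruple. It remains to show that $\mathcal F$ has empty interior.

\subsection{The Perturbation}

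Since $\log\sigma<-\chi$, we have $\dim E^-<\dim E^s$. So there is a unit vector $e\in E^s(y'_*)\cap E^+(y'_*)$, and $Q(e)\ge3/4$. Choose a smooth vector field $V$, supported in the ball of radius $\delta/2$ around $y'_*$, with
\[
V(y'_*)=\delta e,\qquad |V|\le C\delta,\qquad \|DV\|\le C .
\]
In the volume preserving case, take $V$ divergence free. Let $\Phi_t$ be its flow. Fix $T\in\mathcal V$ and put $T_t=\Phi_t\circ T$, for $t$ in an interval around $0$ on which $T_t\in\mathcal V$.

The continuation $z_j(t)=T_t^jh_{T_t}z$ of an orbit is differentiable in $t$. Its derivative is the bounded solution of $\dot z_{j+1}=DT_t\,\dot z_j+V(z_{j+1})$, namely
\[
\dot z_j=\sum_{i\ge0}DT_t^{i}\,\Pi^sV(z_{j-i})-\sum_{i\ge1}DT_t^{-i}\,\Pi^uV(z_{j+i}),
\]
where $\Pi^s,\Pi^u$ are the projections of the hyperbolic splitting. Thus $|\dot z_j|\le C\delta$. For a pair in $\mathcal P$, the only visit of either orbit to $\supp V$ at a time $|j|\le m$ is that of $y'$ at time $0$. With our choices of $m$, $\eta$ and $\mathcal V$, this gives
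\begin{equation}\label{eq:move}
|\dot v_0-\delta e|\le\delta/8 .
\end{equation}
Moreover, $\partial_tDT_t=(DV\circ T_t)\,DT_t$ is bounded by $C$, and it vanishes on the segments defining $\sB_j$ for $0\le j<m$. The second derivatives of $T_t$ are bounded on $\mathcal V$. Hence
\begin{equation}\label{eq:matrix}
\|\dot\sB_j\|\le C(\delta+\mathbf 1_{j\ge m}).
\end{equation}

\subsection{Proof of Theorem \ref{thm:3}(2)}

Suppose that one pair in $\mathcal P$ gives a fast sequence $v_j$ at the parameter $t$, and that a pair at distance $\Delta$ from it gives a fast sequence $\tilde v_j$ at a parameter $\tilde t>t$. The difference $w_j=\tilde v_j-v_j$ satisfies
\[
w_{j+1}=\sB_jw_j+(\tilde\sB_j-\sB_j)\tilde v_j,\qquad |v_j|,|\tilde v_j|\le C\delta(\theta\sigma)^j .
\]
By \eqref{eq:matrix} and the H\"older continuity of the conjugacies,
\[
\|\tilde\sB_j-\sB_j\|\le C(\tilde t-t)(\delta+\mathbf 1_{j\ge m})+C\min\{1,C^j\Delta^\alpha\}.
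\]
Let $n\to\infty$ in \eqref{eq:sum}. With a smaller exponent $\alpha$, we obtain
\[
Q(w_0)\le C\delta(\tilde t-t)(\delta+\theta^m)+C\Delta^{\alpha}.
\]
On the other hand, \eqref{eq:move} gives $Q(w_0)\ge\frac12\delta(\tilde t-t)-C\Delta^\alpha$. Since $m$ is large and $\delta$ is small, it follows that
\[
\tilde t-t\le C\delta^{-1}\Delta^\alpha .
\]
So $\{t:T_t\in\mathcal F\}$ is a H\"older image of a subset of $Z_L^2$. By Lemma \ref{lem:Z} it has dimension zero, and its complement accumulates at $t=0$. Hence $\mathcal F$ has empty interior. Countably many neighborhoods $\mathcal U$ cover $\mathcal A^q$, which completes the proof. In the volume preserving case the maps $T_t$ preserve volume, and the same argument applies. \qed

\end{document}
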